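# Approximation schemes for metric labeling in planar and bounded-genus graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic $(1+\varepsilon)$-approximation algorithm for Metric Labeling in edge-weighted planar graphs. It runs in $n^{O(\delta/\varepsilon)}k^{O(1)}$ time, where $k$ is the number of labels and $\delta$ is the doubling dimension of the label metric. This is a polynomial-time approximation scheme (PTAS) for doubling metrics, and a quasi-polynomial one for all metrics, with arbitrary edge weights and assignment costs. Both results cover 0-Extension and extend to every fixed surface, orientable or not. The main tool is a separator along which an arbitrary labeling can be described accurately with few bits.

## 1 Introduction

Many tasks in image analysis and spatial classification assign a value, such as a color or a displacement, to each cell of a grid or mesh. Every cell has its own preferences, and neighboring cells should receive similar values. The strength of this coupling can vary greatly from place to place, and the values often range over a large set in a space of small dimension. The underlying graph is typically planar or drawn on a simple surface.

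The standard model for such tasks is **Metric Labeling** [BVZ01, KT02]. We are given a graph $G=(V,E)$ with edge weights $w_e\ge0$, a metric space $(L,d)$ of $k$ *labels*, and assignment costs $c(v,a)\in[0,\infty]$. We seek a labeling $f:V\to L$ minimizing $\mathrm{cost}(f)=\mathrm{asg}(f)+\mathrm{sep}(f)$, where
$$\mathrm{asg}(f)=\sum_{v\in V}c(v,f(v)),\qquad \mathrm{sep}(f)=\sum_{uv\in E}w_{uv}\,d(f(u),f(v)).$$
In **0-Extension**, some vertices have prescribed labels and the others have no assignment costs. With the uniform metric, this is Multiway Cut.

In general graphs, Metric Labeling has an $O(\log k)$-approximation [KT02, FRT04] and no constant-factor approximation unless P = NP [CN07]. It remains NP-hard in planar graphs [DJPSY94]. There, 0-Extension has a constant-factor approximation [CKR05] (see [CZ26] for a recent account), and Multiway Cut has a PTAS [BHKM12]. Baker's technique handles a maximization variant [FLM15]. Without the triangle inequality, planar minimization is essentially inapproximable even with three labels [LSH16]. To our knowledge, no approximation scheme was known for planar Metric Labeling or planar 0-Extension, even in quasi-polynomial time or with labels in the Euclidean plane.

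We give such schemes. The closest earlier work is on embedding planar metrics into graphs of small treewidth, by Cohen-Addad, Le, Pilipczuk and Pilipczuk [CLPP23] and, with optimal width $O(\log n/\varepsilon)$, by Le [Le26]. These embeddings reroute the edges crossing a separator through a few portals. From Le we take the idea of measuring distances relative to balls of equal mass and of building separators from paths in a forest. Enumerating the labels of the portals takes $k^{O(\log n/\varepsilon)}$ time, which is enough only for a quasi-polynomial scheme.

Our main contribution is a separator whose portals form a connected chain along which the required precision changes slowly. On average, the label of a portal then takes $O(\delta)$ bits given that of its neighbor, as in the classical count of Lipschitz curves [KT59].

Two further known ideas are used. We pass from lengths to capacities by multiplicative weights, following Räcke [Räc08] and Andersen and Feige [AF09]. We also cut the surface open before running a planar scheme, as Borradaile, Demaine and Tazari [BDT09] do for connectivity problems; our cuts follow shortest noncontractible cycles, as in [IS07]. The result is the following.

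**Theorem 1.** *Consider instances of Metric Labeling with $n=|V|+|E|$ and a label metric of doubling dimension at most $\delta$, where $\delta\ge1$. For $0<\varepsilon\le1$, a deterministic algorithm finds a labeling $\hat f$ with*
$$\mathrm{cost}(\hat f)\le \mathrm{asg}(f)+(1+\varepsilon)\,\mathrm{sep}(f)\qquad\text{for every labeling } f.$$
*It takes $n^{O(\delta/\varepsilon)}k^{O(1)}$ time in planar graphs and $n^{O_g(\delta/\varepsilon)}k^{O_{g,\varepsilon}(1)}$ time in graphs of Euler genus $g$.*

Thus there is a PTAS when the labels lie in any normed space of fixed dimension. Every metric has doubling dimension at most $\log_2k$, so there is a quasi-polynomial scheme for all metrics. We do not obtain polynomial time for arbitrary metrics.

## 2 Preliminaries

Running times omit a factor polynomial in the bit length of the input. Graphs may have parallel edges but no loops. We delete input edges of weight zero and treat components separately, so $G$ is connected. We write $B(x,r)$ for a closed ball. Doubling dimension at most $\delta$ means that every ball is covered by $2^\delta$ balls of half its radius.

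We use standard facts about surfaces [MT01]. Euler genus is additive over components. Cutting along a noncontractible cycle and capping the holes gives surfaces of smaller Euler genus. For fixed $g$, a minimum-genus embedding and a shortest noncontractible cycle can be found in polynomial time.

Our algorithm assigns auxiliary *lengths* $\ell_e>0$ to the edges. The *area* is $A=\sum_e w_e\ell_e$, and the *spread* is $\max\ell_e/\min\ell_e$. The lengths are *even* if the products $w_e\ell_e$ are within a factor $n^{O(1)}$ of each other. We need two published theorems, both with deterministic polynomial-time algorithms.

**Theorem 2** ([Mil86]). *A simple plane triangulation with $N$ vertices and a probability measure on them has a simple cycle of length $O(\sqrt N)$ with mass at most $2/3$ strictly on each side.*

**Theorem 3** ([KPR93]). *For each $g$ there is $\beta\ge1$ with the following property. In a graph of Euler genus at most $g$ and area $A$, for every $r>0$, one can remove edges of total weight at most $\beta A/r$ so that any two vertices that remain connected are at distance at most $r$ in the original graph.*

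A *load* is a vector $\lambda\in\mathbb R_{\ge0}^E$. Its *price* is $\sum_e\lambda_e\ell_e$, and its value on a labeling is $\lambda(f)=\sum_{uv}\lambda_{uv}d(f(u),f(v))$. A walk defines a load by counting traversals. The value of this load is at least the distance between the labels of the walk's ends.

**Definition 4** (Solver). An *$\varepsilon$-solver* for $(G,w,\ell)$ consists of a load $\lambda$ of price at most $\varepsilon A$ and a procedure that, given any assignment costs, returns $\hat f$ with
$$\mathrm{cost}(\hat f)\le\mathrm{cost}(f)+\lambda(f)\qquad\text{for all } f.$$
The load does not depend on the assignment costs.

At the expense of a factor $2$ in $\varepsilon$, we may scale the lengths and round them up to integers. Let $\hat G$ then be the subdivision of $G$ into unit edges, which inherit their weights. We call its vertices *points*. Walks in $\hat G$ may pause, so they can be padded to any greater length.

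To construct a solver, it suffices to give a load on $\hat G$ and prove the inequality for all labelings of $\hat G$, where new points have no assignment costs. Indeed, give each edge of $G$ the smallest load among its unit edges, and extend a labeling of $G$ so that it changes only on that unit edge. Conversely, a load on $G$ can be copied to the unit edges at the same price.

## 3 Seams and Structure Theorem

In this section $G$ is planar with integer lengths, and $\Delta$ is its total length. The integer parameter $m$ will later be $\Theta(\log n/\varepsilon)$. The absolute constant $\kappa\ge3$ is fixed in the proof of Lemma 9.

**Definition 5** (Portal system). A *portal system* is a rooted forest whose nodes are called *portals*. Each portal $p$ has a *location* $\pi(p)\in V(\hat G)$ and a *tolerance* $s_p>0$. A portal $p$ with parent $p'$ has a *link*, which is a walk from $\pi(p)$ to $\pi(p')$ of length $\ell_p\ge\max(s_p,s_{p'})$. The *size* of a root is $m$, and the size of any other portal is $\kappa+\log_2(\ell_p/s_p)$. The size of the system is the sum of these sizes.

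The size measures how many bits are needed to describe the portals' labels. We also use *anchors*, which have locations and whose labels are described exactly. A vertex of $G$ is its own location.

**Theorem 6** (Structure Theorem). *Let $a=\min_ew_e\ell_e$ and $\eta=\log(2A/a)/m$. Suppose that all lengths are at least $2$, that $a>m^2w(E)$, and that $\eta$ is below a suitable absolute constant. In time polynomial in $n$, $m$ and $\Delta$ we can construct:*

- *a rooted tree and a partition of $V$ among its leaves;*
- *for each node $U$, an anchor $a_U$ and portal systems $P_U$ and $P'_U$ of size $O(m)$;*
- *a weighted graph $H$ on $V$, the anchors and the portals;*
- *a load $\lambda_0$ on $\hat G$ of price $O(\eta A)$.*

*With $X_U=P_U\cup\{a_U\}$, they satisfy the following.*

- **(H1)** *Every edge of $H$ lies within some $X_U\cup P'_U$, or joins $X_U\cup P'_U$ to $X_{U'}$ for a child $U'$ of $U$, or joins a vertex assigned to a leaf $U$ to $X_U$.*
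- **(H2)** *$\mathrm{sep}_G(\varphi)\le\mathrm{sep}_H(\varphi)$ for every labeling $\varphi$ of $H$.*
- **(H3)** *$\mathrm{sep}_H(f\circ\pi)\le\mathrm{sep}_{\hat G}(f)+\lambda_0(f)$ for every labeling $f$ of $\hat G$.*
- **(H4)** *$\sum_p\deg_H(p)\,s_p=O(\eta A)$, where $p$ ranges over all portals and degrees are weighted.*

### 3.1 Seams: overview

We obtain the tree by cutting recursively along separators of the following kind.

Let $T$ be a simple triangulation of the sphere with at least four vertices and unit lengths. Let its edge weights be nonnegative with total $\alpha m^2$, where $\alpha>0$ and $m\ge2$. Let $\mu:V(T)\to[0,2\alpha)$ have total at most $2\alpha m^2$, with $\mu(x)$ at least half the weighted degree of $x$. As in [Le26], define the *scale*
$$\rho(x)=\min\{r\in\mathbb N:\ \mu(B(x,r))\ge2\alpha\}.$$
Then $\rho\ge1$, and $\rho$ changes by at most $1$ along an edge. When we speak of the scale or position of an edge, or of a vertex subdividing it, we mean that of either end of the edge.

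**Definition 7** (Seam). Let $T'$ be a plane graph obtained from $T$ by subdividing some edges once and adding edges between the new vertices. A *seam* consists of such a $T'$, a set $S\subseteq V(T')$ partitioned into $O(m)$ connected *cells*, a set $D\subseteq E(T)$ of *cut edges*, and a partition of $V(T)$ into *inner* and *outer parts*, such that:

- **(S1)** $T'[S]$ has at most two components. Each cell $C$ has a center $x_C\in V(T)$. With $\rho_C=\rho(x_C)$, all vertices of $C$ have scale $\Theta(\rho_C)$ and are within distance $O(\rho_C)$ of $x_C$ in $T$.
- **(S2)** Every cut edge contains a vertex of $S$, and $\sum_{e\in D}w_e\rho(e)=O(\alpha m)$.
- **(S3)** The outer parts are the sets $V(T)\cap K$ for the components $K$ of $T'-S$. An edge of $T$ outside $D$ has both ends in one part, and it avoids $S$ if that part is outer.
- **(S4)** Every inner part lies in a ball $B(x,\lfloor\rho(x)/2\rfloor)$.

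**Theorem 8** (Seam Theorem). *Given two probability measures on $V(T)$, we can find in polynomial time a seam whose outer parts have mass at most $2/3$ in each measure. All implied constants are absolute.*

We prove this theorem in Section 5. Note that by (S1), adjacent cells have scales within a constant factor of each other.

### 3.2 Splitting a piece

A *piece* $U$ has a nonempty set of *free* vertices from $V$, a portal system $P_U$, and a set of *strands*. A strand is a weighted edge from a free vertex to another free vertex or to a portal, together with a walk between their locations. All walks have length at least $2$, and the graph of strands and links must be planar. The area $A(U)$ is the sum of weight times length over the strands.

The root piece is $G$, with no portals. A piece is a leaf if no strand joins two free vertices.

A piece also has an anchor $a_U$ and a radius $R_U\le2\operatorname{diam}(U)$, such that all free vertices are within $R_U$ of $\pi(a_U)$. Here $\operatorname{diam}(U)$ is the diameter in $\hat G$ of the set of free vertices. A child inherits its parent's anchor location and radius if the inequality remains true. Otherwise, and at the root, we take any free vertex as the location and the diameter as the radius. Thus the radius at least halves whenever the location moves. Edges from free vertices to the anchor are called *ties*. They are exempt from planarity and do not count toward the area.

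We build $H$ from $G$ by repeatedly replacing an edge with a path whose edges have the same weight. An edge that is neither a strand nor a tie is *final*. In a leaf, all strands and ties become final. The path replacing an edge of $G$ has no interior vertex in $V$, so the strands of a piece have total weight at most $2w(E)$.

**Triangulating a piece.** Let $U$ be a nonleaf piece with $|P_U|\le m^2$. Give the links weight zero, and connect the components by temporary edges of weight zero with walks of length $\Delta$. Subdivide everything into unit edges. The result is a simple connected plane graph whose vertices have locations, read off from the walks.

In each face with boundary length $b$, insert $b$ concentric cycles of length $b$. Join vertex $i$ of each cycle to vertices $i$ and $i+1$ of the preceding cycle or of the boundary walk. Cone off the last cycle, and give all new edges weight zero. Call the result $T$.

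This creates no shortcuts: a path in a face that avoids the cone vertex projects to the boundary, and one that uses it is longer than $b$. Hence the distance in $T$ between two located vertices is at least the distance between their locations.

Put $\alpha=A(U)/m^2$. Let $\mu(x)$ be half the weighted degree of $x$, plus $\alpha$ if $x$ is a portal. A strand with two free ends is an original edge, so $\alpha\ge a/m^2>w(E)$. Therefore $\mu$ meets the requirements of Section 3.1.

In the following algorithm, $c_0$ is a sufficiently large integer constant.

> **Algorithm Split$(U)$.**
>
> *Input.* A nonleaf piece $U$.
>
> *Output.* A portal system $P'_U$ and the children of $U$.
>
> 1. Apply Theorem 8 to $T$. The first measure is proportional to weighted degree. The second is proportional to portal size, or arbitrary if $P_U$ is empty.
> 2. For each cell $C$, create a portal $q\in P'_U$ with $s_q=\min(\rho_C,\Delta)$. Give it the location of a located vertex in $B(x_C,\rho_C)$. Link these portals along a spanning forest of the adjacency graph of the cells, using walks of length $c_0\max(s_q,s_{q'})$.
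> 3. Replace each strand $xy$ containing a cut edge by a path $x,q,q',y$. Here $q$ is the portal of the first vertex of $S$ on the first cut edge met from $x$, and $q'$ is defined likewise from $y$. At the start $z$ of that cut edge, the walk makes a detour to $\pi(q)$ and back, of length $c_0s_q$ each way; likewise for $q'$. Discard the middle edge if $q=q'$.
> 4. Create a child for each part containing a free vertex. It receives the free vertices of the part, their strands, and copies of the portals of $P_U$ in the part. An outer child also receives a copy of all of $P'_U$. Every copy has half the tolerance of its original.
> 5. In an outer child, consider each old portal $p$ whose link contains a cut edge. Define $z$ and $q$ as in step 3, starting from $p$. Relink the copy of $p$ through $z$ to the copy of $q$, padding to length $\ell_p+c_0s_q$.
> 6. In an inner child $U'$, make every portal a root. Replace each strand $xq$ with $q\in P'_U$ by the path $x,a_{U'},q$.
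> 7. In every child $U'$, replace each remaining strand $xp$ that ends at a portal by the path from $x$ through the copy of $p$ to $p$; its first edge keeps the walk. Replace each old tie $xa_U$ by the path $x,a_{U'},a_U$.

The located vertex in step 2 exists because $B(x_C,\rho_C)$ has positive mass. The required walks exist by (S1) and because $\hat G$ has diameter at most $\Delta$.

**Lemma 9.** *There is an absolute constant $\sigma$ such that, if $m$ is large enough and $P_U$ has size at most $\sigma m$, then:*

1. *every child is a piece;*
2. *$P'_U$ and the portal systems of the children have size at most $\sigma m$;*
3. *each child has area at most $\frac34A(U)$, and their total area is at most $(1+O(1/m))A(U)$.*

*Proof.* We take $m\ge\sigma$, so that $|P_U|\le m^2$.

By (S4), an inner part has $\mu$-mass less than $2\alpha$. Its child therefore has at most one portal and area less than $2A(U)/m^2$. Its strands form a subgraph of the parent's graph, so it is planar.

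For an outer child, contract every cell of $T'$ to a vertex. By (S3), the child's strands and links appear as internally disjoint paths of three kinds: old paths avoiding $S$, initial segments ending at their first vertex of $S$, and edges between cells. So this child is planar too. Its parent pointers are acyclic, since new portals never point to old ones. The inequalities of Definition 5 hold by construction. This proves (1).

By (S1), $P'_U$ has at most two roots, and each of its $O(m)$ other portals has size $\kappa+O(1)$. Hence it and its copies have size at most $c_2m$, for some $c_2\ge1$ depending only on $\kappa$.

In step 5, the ball $B(z,\ell_p)$ contains two portals, so $\rho(z)\le\ell_p$ and $s_q=O(\ell_p)$. Relinking and halving therefore increase the size of an old nonroot portal by at most a constant $c_1\ge1$ independent of $\kappa$. Set $\kappa=10c_1$ and $\sigma=4c_2$. An outer child then has size at most
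$$\tfrac{11}{10}\cdot\tfrac23\,\sigma m+c_2m\le\sigma m,$$
which proves (2).

Each cut edge causes at most two detours in step 3. By (S1) and (S2),
$$\sum_{\text{detours}}(\text{weight of the strand})\cdot\rho_C=O(\alpha m)=O(A(U)/m),\tag{1}$$
where $C$ is the cell of the detour's portal. Apart from detours, the strands of a child use only edges of $T$ within its part, each at most once. For an outer part, these edges weigh at most $\frac23A(U)$. This proves (3). ∎

### 3.3 Proof of Theorem 6

Apply Split recursively, and let $H$ consist of the final edges. Leaves have $P'_U=\varnothing$.

Nonleaf pieces have area at least $a$, so by Lemma 9 the depth is $O(\log(2A/a))=O(\eta m)$. The pieces on any one level have total area $O(A)$. Hence the left side of (1), summed over all splits, is $O(\eta A)$. Each level has at most $n$ pieces, and walk lengths grow by $O(\Delta)$ per level, so the construction takes polynomial time.

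Property (H1) follows by inspecting the algorithm, and (H2) is the triangle inequality.

For (H4), consider a detour of weight $w$ to a portal $q$. It inserts $q$ into a path. Later splits insert a single sequence of copies of $q$, with tolerances $s_q/2,s_q/4,\dots$. Together they contribute at most $4ws_q$, and (1) gives the bound.

For (H3), put every detour into $\lambda_0$, multiplied by its weight. The original walks and the detours account for all final edges except those arising from step 6.

A strand $xq$ replaced in step 6 ends up as a path from $x$ through a sequence of anchors to $a_{U'}$ and then to $q$. Join consecutive locations on this path by shortest paths, and add these to $\lambda_0$ with the strand's weight. The radius halves whenever the anchor moves, so the portion from $x$ to $a_{U'}$ has length at most $3R_{U'}\le6\operatorname{diam}(U')$.

The vertex $z$ of the corresponding detour lies in the same inner part as $x$. By (S4), that part has diameter $O(\rho(z))=O(\rho_C)$. The whole path thus has length $O(\rho_C)$. By (1), $\lambda_0$ has price $O(\eta A)$. ∎

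## 4 Obtaining the approximation scheme

We first construct a solver for planar graphs with lengths of moderate spread. We then remove these two restrictions in turn. Finally, we choose a sequence of length functions for which the average load is small on every edge.

### 4.1 Dynamic programming over the pieces

**Lemma 10.** *For a portal system $P$ of size at most $\sigma m$, we can list $k^{O(1)}2^{O(\delta m)}$ labelings of $P$, up to a factor polynomial in the bit length, and find a load $\lambda_P$ of price at most $2$, with the following property. For every labeling $f$ of $\hat G$, some listed $\varphi$ satisfies*
$$d\bigl(\varphi(p),f(\pi(p))\bigr)\le s_p\,\lambda_P(f)\qquad\text{for all }p\in P.$$

*Proof.* Let $N$ be the number of nonroots. There are at most $\sigma$ roots, so we may assume $N>0$. For $r\ge0$, fix a maximal set $L_r\subseteq L$ with pairwise distances greater than $r$. Let $d_{\min}$ and $d_{\max}$ be the extreme positive distances in $L$.

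Enumerate a number $t$ that is either $0$ or a power of two between $d_{\min}/(N\max_p\ell_p)$ and $2d_{\max}$. Also enumerate integers $j_p\ge0$ for the nonroots with $\sum j_p\le\sigma m$. For each choice, list all $\varphi$ such that
$$\varphi(p)\in L_{ts_p}\ \text{ for every }p,\qquad d(\varphi(p),\varphi(p'))\le2^{j_p}ts_p\ \text{ for every $p$ with parent }p'.$$
There are $2^{O(m)}$ choices of the $j_p$ and at most $k^\sigma$ choices for the roots. Given its parent's label, a nonroot has at most $2^{\delta(j_p+1)}$ choices. This gives the claimed count.

Let $\lambda_P$ be the sum of the links, where the link of $p$ has coefficient $2/(N\ell_p)$. Its price is at most $2$. Given $f$, put
$$d_p=d\bigl(f(\pi(p)),f(\pi(p'))\bigr),\qquad \tau=\frac1N\sum_p\frac{d_p}{\ell_p}.$$
Then $2\tau\le\lambda_P(f)$. If $\tau=0$, then $f\circ\pi$ is listed with $t=0$.

Otherwise choose a power of two $t\in[\tau,2\tau)$, and let $\varphi(p)$ be a point of $L_{ts_p}$ nearest to $f(\pi(p))$. The error is at most $ts_p$, as required. It remains to see that $\varphi$ is listed. With $x_p=d_p/(t\ell_p)$, we have $\sum x_p\le N$ and
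$$d(\varphi(p),\varphi(p'))\le d_p+ts_p+ts_{p'}\le(2+x_p)\,t\ell_p .$$
So we can take $j_p\le\log_2(\ell_p/s_p)+2+x_p$. Since $\kappa\ge3$, these integers sum to at most the size of $P$. ∎

**Lemma 11.** *A planar graph with even lengths of spread $\Phi$ has an $\varepsilon$-solver that is constructed and run in $n^{O(\delta/\varepsilon)}(k\Phi)^{O(1)}$ time.*

*Proof.* Evenness gives $A/a\le n^{O(1)}$, and $A\ge w(E)\min\ell_e$. Choose $m=\Theta(\log n/\varepsilon)$, and scale and round the lengths so that the smallest is $m^2n^{O(1)}$. Then Theorem 6 applies, with $\eta$ a sufficiently small multiple of $\varepsilon$.

We minimize $\mathrm{asg}+\mathrm{sep}_H$ over the labelings of $H$ that use a listed labeling on every portal system. By (H1), this is a dynamic program whose states at $U$ are the labelings of $X_U$. At a leaf, the free vertices are optimized independently. At any other node, we try every listed labeling of $P'_U$ and then optimize the state of each child independently. The time is polynomial in the number of states.

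Given a labeling $f$ of $\hat G$, label $V$ and the anchors by $f\circ\pi$, and label the portal systems by Lemma 10. By (H3) and the triangle inequality, this costs at most $\mathrm{cost}(f)+\lambda(f)$, where
$$\lambda=\lambda_0+\sum_{P}\sum_{p\in P}\deg_H(p)\,s_p\,\lambda_P .$$
By (H4), $\lambda$ has price $O(\eta A)\le\varepsilon A$. By (H2), restricting the computed labeling to $V$ does not increase its cost. ∎

### 4.2 Planarizing the graph

**Lemma 12.** *A graph of Euler genus at most $g$ with even lengths of spread $\Phi$ has an $\varepsilon$-solver that is constructed and run in $n^{O_g(\delta/\varepsilon)}k^{O_{g,\varepsilon}(1)}\Phi^{O(1)}$ time.*

*Proof.* Let $J=\Theta_g(1/\varepsilon)$ be a large enough integer, and make all lengths integers of size at least $J2^{J+1}$. Suppose $G$ is not planar. Take a minimum-genus embedding and a shortest noncontractible cycle $\gamma$, of length $s$. Put $t_0=\lfloor s/(J2^{J+1})\rfloor\ge1$, and mark $O(J2^J)$ points of $\gamma$ at spacing at most $t_0$.

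Let $W_t$ be the weight of the edges of $\hat G$ leaving $B(\gamma,t)$. We have $\sum_tW_t\le A$ and $\sum_{t_0\le t<2^Jt_0}1/t\ge J/2$. So some $t$ in this range satisfies $tW_t\le2A/J$.

Cut the edges leaving $B(\gamma,t)$. Also apply Theorem 3 to $\hat G$ with $r=s/8$, and cut those of its edges that lie inside $B(\gamma,t)$. Every point of this ball is within $2t\le s/J$ of a marked point. The sum, over the cut edges, of weight times distance to the marked points is therefore at most
$$2tW_t+\frac sJ\cdot\frac{8\beta A}{s}=O(\beta A/J).$$

A remaining component inside $B(\gamma,t)$ lies in a ball of radius $s/8$. The fundamental cycles of a breadth-first tree of that ball are shorter than $s$, so they are contractible. The ball therefore lifts to the universal cover of the surface and is planar. Every other component avoids $\gamma$ and has smaller Euler genus.

Delete the edges of $G$ that contain a cut edge, and repeat in each nonplanar component. There are at most $g$ rounds, each with at most $g$ such components. We end with a planar graph and a set $Z$ of $2^{O_g(1/\varepsilon)}$ marked points.

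Replace each deleted edge $uv$ by a path $u,z,v$, where $z\in Z$ is nearest to the edge. The detours to $Z$ form a load of price $O(g\beta A/J)$. Enumerate all $k^{|Z|}$ labelings of $Z$. For each one, the edges to $Z$ become assignment costs, and we apply Lemma 11 with $\varepsilon/2$ to every component. Return the best result. The sum of all these loads has price at most $\varepsilon A$. ∎

### 4.3 Reducing the spread

**Lemma 13.** *For even lengths of arbitrary spread, there is an $\varepsilon$-solver within the time bounds of Theorem 1.*

*Proof.* Let $r$ be an integer power of $2n$. Delete the edges longer than $r$, contract those shorter than $r/n$, and apply Theorem 3 with parameter $r$. Let $F(r)$ consist of the long edges and those removed by the theorem. Each component of $G-F(r)$ has diameter at most $2r$ in $G$.

The intervals $[r/n,r]$ are disjoint, and the powers $r<\ell_e$ sum to at most $2\ell_e$. Hence $\sum_r r\,w(F(r))\le(\beta+2)A$. Let $J=\Theta(\beta/\varepsilon)$. For some offset $0\le\theta<J$, the numbers $r_j=(2n)^{jJ+\theta}$ and the sets $F_j=F(r_j)$ satisfy
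$$\sum_jr_j\,w(F_j)\le(\beta+2)A/J.\tag{2}$$

An edge of $F_{j+1}$ is longer than $r_j$, so $F_{j+1}\subseteq F_j$. Use the polynomially many levels from the last with $F_j=E$ to the first with $F_j=\varnothing$. The components of the graphs $G-F_j$ form a tree of *clusters* with singletons at the bottom. Write $C_j(u)$ for the level-$j$ cluster containing $u$, and choose a representative $v_C$ in each cluster $C$.

Regard the clusters as vertices, identifying the bottom ones with $V$. Replace each edge $uv\in F_j\setminus F_{j+1}$ by the path
$$u,\dots,C_{j-1}(u),\,C_j(u),\,C_j(v),\,C_{j-1}(v),\dots,v.$$
Restricting a labeling of this graph to $V$ does not increase its cost. Conversely, extend a labeling $f$ of $G$ by $C\mapsto f(v_C)$. The additional cost is bounded by a load of price $O(\sum_jr_jw(F_j))$, made of shortest paths between vertices of a common cluster.

The middle edge $C_j(u)C_j(v)$ joins two children of one cluster, or is a loop and is dropped. Give it length $\ell_{uv}+4r_j$. Call the graph of middle edges on the children of a cluster its *block*. A block is a minor of $G$. Its lengths have spread $n^{O(J)}$, and they are even because $\ell_{uv}\ge r_j/n$. Construct an $\varepsilon/4$-solver for every block by Lemma 11 or Lemma 12.

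Working upward, compute for every cluster $C$ and label $b$ a labeling of the clusters below $C$, given that $C$ has label $b$. For this, run the solver of the block of $C$. The assignment cost of label $b'$ at a child $C'$ is the cost already computed for $(C',b')$, plus $d(b,b')$ times the weight between $C'$ and $C$. At the bottom these costs are the input costs, and at the root we take the best label.

By induction, the result costs at most the cost of the extension of $f$ plus the values of the block loads on that extension. Transfer each block load to $G$, along the walk from one representative through $uv$ to the other. This does not increase its price. By (2), the blocks have total area at most $2A$, and the total price of all loads is at most $\varepsilon A$. ∎

### 4.4 Choosing the lengths

> **Algorithm Label$(G,w,c,\varepsilon)$.**
>
> *Input.* An instance with $M=|E|\ge1$ edges.
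>
> *Output.* A labeling of $G$.
>
> 1. Set $y_e=1$ for every edge, and $R=M\lceil1+\ln M\rceil$.
> 2. Repeat $R$ times:
>    - Set $Y=\sum_ey_e$ and $\ell_e=(y_e/Y+1/M)/w_e$.
>    - Construct and run the $\varepsilon$-solver of Lemma 13. Let $\lambda$ be its load.
>    - With $x_e=\lambda_e/w_e$, multiply each $y_e$ by $1+x_e/(2\varepsilon M)$.
> 3. Return the cheapest labeling found.

**Lemma 14.** *For every labeling $f$, the output of Label costs at most $\mathrm{cost}(f)+6\varepsilon\,\mathrm{sep}(f)$.*

*Proof.* In each round the lengths are even and have area $2$. Hence $\sum_ex_e(y_e/Y+1/M)\le2\varepsilon$. It follows that $x_e\le2\varepsilon M$ and that $Y$ grows by a factor of at most $1+1/M$. At the end, $Y\le Me^{R/M}\le e^{2R/M}$.

Since $1+z\ge2^z$ on $[0,1]$, the final $y_e$ is at least $2^{\sum x_e/(2\varepsilon M)}$, where the sum is over the rounds. Thus the average of $x_e$ is at most $4\varepsilon/\ln2<6\varepsilon$ for every edge. Averaging the inequality of Definition 4 over the rounds proves the claim. ∎

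**Analysis of the running time.** There are $O(n\log n)$ calls to Lemma 13. The loads are computed from the input weights and from rounded lengths, so their bit lengths do not grow from round to round. Running Label with $\varepsilon/6$ gives Theorem 1. Only the Seam Theorem remains to be proved.

## 5 A Seam Theorem for planar triangulations

A separator made only of shortest paths may pass through many scales between consecutive portals, and every scale costs bits. We therefore also let the separator travel along curves of roughly constant scale. Such a curve may be long; we control only its diameter and the weight that crosses it.

We use the notation of Section 3.1.

### 5.1 Contours and arcs

Scan the vertices in order of increasing $\rho$. Put $x$ into a set $Q$ if $B(x,\rho(x))$ is disjoint from the balls of the vertices already chosen. Each ball has mass at least $2\alpha$, so $|Q|\le m^2$. Define the *height*
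$$h(x)=\min_{q\in Q}\bigl(\rho(q)+\operatorname{dist}(x,q)\bigr).$$
The Lipschitz property of $\rho$ gives $h\ge\rho$, and the greedy choice gives $h\le3\rho$. Heights of adjacent vertices differ by at most $1$. Every $x\notin Q$ has a neighbor of height $h(x)-1$; fix a *descent edge* to one such neighbor.

For $i\ge0$, choose an integer $\theta_i\in[2^i,2^{i+1})$ minimizing the weight of the edges between heights $\theta_i$ and $\theta_i+1$. These are the *contour edges of level $i$*. Different thresholds give disjoint edge sets. So if $W_i$ is the weight of the contour edges of level $i$, then
$$\sum_i2^iW_i\le\alpha m^2.\tag{3}$$

Every triangle contains zero or two contour edges. Subdivide the contour edges, and join the two new vertices in each such triangle. This is the graph $T'$. It is 2-connected and has faces of size at most $4$. The new vertices form disjoint cycles, which we call *contours*.

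Let $I_i$ be the subgraph of $T$ induced by the vertices of height at most $\theta_i$. Starting with $Q_{-1}=I_{-1}=\varnothing$, let $Q_i$ be a maximal subset of $Q_{i-1}\cup(Q\cap I_i\setminus I_{i-1})$ whose pairwise distances in $I_i$ exceed $2^i$.

Within $I_i$, every vertex descends to $Q$ in fewer than $2^{i+1}$ steps. By induction, every vertex of $Q\cap I_i$ is at distance less than $2^{i+1}$ from $Q_i$. A breadth-first search from $Q_i$ therefore partitions $I_i$ into connected *groups* of radius less than $2^{i+2}$.

A subpath of a level-$i$ contour is *light* if its contour edges have total weight at most $\alpha/2^i$ and their lower ends lie in at most two groups. Consecutive lower ends are equal or adjacent. Hence a light path has diameter $O(2^i)$ in $T$ and scale $\Theta(2^i)$ throughout.

A contour is a *neck* if the path through all its vertices is light. Divide every other contour into *arcs* by walking around it and ending an arc as soon as it is no longer light. Each arc is a light path, possibly empty, followed by at most one more vertex.

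**Lemma 15.** *There are $O(m^2)$ arcs.*

*Proof.* At least half of the arcs are not light. By (3), at most $m^2$ arcs violate the weight condition. It remains to count the arcs that meet three or more groups.

Let $n_i$ be the number of level-$i$ groups adjacent to another such group. All groups met by one of these arcs are of this kind. Contracting the arcs and the groups in $T'$ gives a simple bipartite planar minor in which each arc has degree at least $3$. Such a graph has at most twice as many edges as vertices, so level $i$ has at most $2n_i$ of these arcs.

A graph without isolated vertices has a spanning forest of stars with at least two vertices each. Apply this to the adjacency graph of the $n_i$ groups. The members of $Q_i$ belonging to one star are pairwise within distance $2^{i+4}$ in $I_i$, so at most one of them is in $Q_{i+4}$. Therefore $n_i\le2|Q_i\setminus Q_{i+4}|$. A vertex that leaves the sequence $Q_i$ never returns, so $\sum_in_i\le8|Q|\le8m^2$. ∎

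### 5.2 A connected separator

The next lemma is a connected version of the forest separator used in [Le26].

**Lemma 16.** *Let $F$ be a spanning forest of $T'$ with $N$ trees, and let $\nu$ be a probability measure on $V(T')$. We can find a set $E_0$ of $O(\sqrt N)$ edges that is connected in $T'/F$ and has the following property. If a subgraph $\Gamma$ contains all cycles of $F\cup E_0$, then every component of $T'-V(\Gamma)$ has mass at most $2/3$.*

*Proof.* Move the mass of each vertex to an incident face. Contract $F$, keeping loops and parallel edges; this preserves the faces. While possible, delete an edge between two distinct faces whose union has size at most $4$ and mass at most $1/2$.

The result $M$ is connected and has at least two faces. Each face has size at most $4$, and it either has mass at most $1/2$ or is an original face. At most three faces have mass above $1/4$. Any other face of size at most $2$ must border one of these three, or we could merge again. So at most $15$ faces have size at most $2$, and Euler's formula gives $|E(M)|=O(N)$.

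The second barycentric subdivision of $M$ is a simple triangulation with $O(N)$ vertices. Put the mass of each face of $M$ on its center and apply Theorem 2. For every edge of the resulting cycle, choose a face of $M$ whose closure contains it. Let $E_0$ be the union of the boundaries of the chosen faces. It is connected and has $O(\sqrt N)$ edges.

Every region of the complement of $E_0$ is either a chosen face or disjoint from the cycle. So it has mass at most $2/3$ or is a single original face.

Let $K$ be a component of $T'-V(\Gamma)$. No edge incident with $K$ lies on a cycle of $F\cup E_0$. Hence all faces incident with $K$ belong to one of these regions. There are at least two such faces, so $\nu(K)\le2/3$. ∎

Call a path of descent edges a *slope* if it contains no contour edge; a single vertex is also a slope. Heights on a slope differ by a factor of at most $4$. Thus $\rho$ varies on it by a constant factor, and its length is $O(\rho)$.

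**Lemma 17.** *For every probability measure $\nu$ on $V(T)$, we can find a connected set $\Gamma\subseteq V(T')$, made of $O(m)$ slopes, arcs and necks, such that every component of $T'-\Gamma$ has mass at most $2/3$.*

*Proof.* If some neck has mass at most $2/3$ on each side, take that neck. Otherwise every neck bounds a closed disk of mass less than $1/3$. Two such disks cannot cover the sphere, so they are nested or disjoint. Call the vertex sets of the maximal disks *pockets*.

Partition $V(T')$ into connected *objects*: the pockets, the arcs outside pockets, and the single vertices of $T$ outside pockets. We give some objects a pointer.

- A single vertex outside $Q$ points to the next vertex of $T'$ on its descent edge.
- A pocket disjoint from $Q$ points to a vertex of $T$ adjacent to its neck on the outside. This vertex lies in no pocket, since the necks are disjoint.

No pointer enters a pocket disjoint from $Q$. Indeed, a descent that crosses a neck cannot cross it again, so it ends at a vertex of $Q$ inside that pocket.

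Following pointers from any object, we therefore pass at most one pocket and then one slope. We end at an arc, a vertex of $Q$, or a pocket meeting $Q$. By Lemma 15, there are $O(m^2)$ possible ends. The pointers and spanning trees of the objects thus form a spanning forest $F$ with $O(m^2)$ trees.

Apply Lemma 16. Take all objects reached by following pointers from the ends of the edges of $E_0$. They induce a connected subgraph containing every cycle of $F\cup E_0$.

Finally, replace each pocket among them by its bounding neck. The set stays connected, because the interior of a pocket is adjacent only to its neck. The new components of the complement lie inside pockets and have mass less than $1/3$. ∎

### 5.3 Proof of the Seam Theorem

Apply Lemma 17 to both measures, and let $\Gamma$ be the union of the two sets.

**Balls.** Choose $O(m)$ *centers* $x$ on the slopes of $\Gamma$ such that the balls $B(x,\lfloor\rho(x)/4\rfloor)$ cover these slopes. A constant number per slope suffices. For every arc and neck of $\Gamma$, viewed as a path, also take as centers both ends of its first and last contour edges.

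For each center $x$, choose an integer $t_x\in[\lfloor\rho(x)/4\rfloor,\lfloor\rho(x)/2\rfloor]$ minimizing the weight of the edges leaving $B_x=B(x,t_x)$. There are at least $\rho(x)/4$ choices, and their edge sets are disjoint. The largest of these balls has $\mu$-mass below $2\alpha$, and so total weighted degree below $4\alpha$. Hence the edges leaving $B_x$ weigh at most $16\alpha/\rho(x)$.

**The sets $S$ and $D$.** Call the necks of $\Gamma$ and the light parts of its arcs the *selected paths*. They are pairwise disjoint. Let $S$ consist of the balls $B_x$, the selected paths, and the subdividing vertices of edges with both ends in the union of the balls. Then $S\supseteq\Gamma$. Every ball meets or is adjacent to $\Gamma$, so $T'[S]$ has at most two components.

Let $D$ consist of the edges leaving some $B_x$ and the contour edges of the selected paths. Each ball and each selected path contributes $O(\alpha)$ to $\sum_{e\in D}w_e\rho(e)$. This proves (S2).

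**Parts.** Order the centers. Form the inner parts by assigning each vertex in a ball to the first ball containing it, and define the outer parts as in (S3). Property (S4) is immediate.

The two ends of an edge outside $D$ lie in exactly the same balls. If they lie in none, the edge avoids $S$. This proves (S3). Since $S\supseteq\Gamma$, every outer part has mass at most $2/3$ in both measures.

**Cells.** Assign each vertex $v$ in the union of the balls to the center $x$ minimizing $\operatorname{dist}(v,x)-t_x$, breaking ties by the order of the centers. The cell of $x$ lies in $B_x$. With any vertex $v$, it contains a shortest path from $v$ to $x$. Assign the subdividing vertex of an edge with both ends in balls to the cell of either end. The nonempty cells are now connected in $T'$, and the cell of $x$ has scale $\Theta(\rho(x))$ throughout.

The unassigned vertices of $S$ form subpaths of the selected paths. Each maximal such subpath is adjacent to a vertex assigned in the previous paragraph. This is either its neighbor on the selected path or an end of that path's first contour edge. Add the subpath to that vertex's cell, say the cell of $x$.

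The subpath is light, so its scale is constant up to a fixed factor, and its diameter is at most a constant times that scale. By adjacency, this scale is $\Theta(\rho(x))$. This proves (S1) and completes the proofs of Theorems 8 and 1. ∎

## 6 Conclusion and Outlook

Metric Labeling on any fixed surface has a PTAS for doubling label metrics and a quasi-polynomial approximation scheme for all label metrics. In particular, neither it nor 0-Extension is APX-hard on these graphs unless NP has quasi-polynomial-time algorithms.

The main remaining question is whether arbitrary label metrics admit a PTAS. The dimension enters only in Lemma 10, where a portal has few possible labels given the label of its parent. This fails for the uniform metric, so our result does not subsume the PTAS for planar Multiway Cut [BHKM12].

A second question concerns graphs excluding a fixed minor. Le's embedding extends to them [Le26], but our contours run through the faces of an embedding. A version of the Seam Theorem that tolerates vortices and clique-sums would be the natural next step.
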